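\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cB{{\mathcal B}} \def\cC{{\mathcal C}} \def\cD{{\mathcal D}}
\def\cE{{\mathcal E}} \def\cG{{\mathcal G}} \def\cH{{\mathcal H}}
\def\cL{{\mathcal L}} \def\cR{{\mathcal R}} \def\cW{{\mathcal W}}
\def\fa{{\mathfrak a}}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Borg--Marchenko theory at a single energy]{Borg--Marchenko theory at a single energy and Calder\'on's problem with local data for rough coefficients}
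\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that, in every dimension $n\ge2$, a bounded measurable potential is determined by the Dirichlet-to-Neumann map at a single energy on an arbitrarily small open piece of the boundary. The domain may be bounded or unbounded and is itself determined by these data. The potential may be complex and need not decay. In particular, one value of the multidimensional Titchmarsh--Weyl function on one boundary patch determines the Schr\"odinger operator. The same method solves Calder\'on's problem with local data for Lipschitz conductivities.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded real potential $q$ on $(0,\infty)$ and nonreal $\lambda$, let $f_\lambda$ be a nontrivial square integrable solution of $-f''+qf=\lambda f$. The Titchmarsh--Weyl function
\[
 m(\lambda)=f_\lambda'(0)/f_\lambda(0)
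\]
owes its importance to two classical facts. First, its behaviour near the real axis describes the spectrum of the Dirichlet operator. Second, by the theorem of G.~Borg and V.\,A.~Marchenko \cite{B52,M50}, it determines $q$. In higher dimensions the role of $m(\lambda)$ is played by the Dirichlet-to-Neumann map $M(\lambda)$. J.~Behrndt and J.~Rohleder \cite{BR16} proved the analog of the first fact for $-\Delta+q$ on an exterior domain, assuming only that $q$ is real, bounded and measurable. They also showed that the restrictions of the operators $M(\lambda)$ to an open subset of the boundary, for all $\lambda$, determine the Dirichlet operator up to unitary equivalence \cite{BR12,BR20}.

This paper establishes the second fact for bounded measurable potentials, in a form which has no one-dimensional counterpart. Let $\Omega_1,\Omega_2\subset\R^n$, $n\geq2$, be bounded or unbounded Lipschitz domains which coincide near an open piece $\Gamma$ of their boundaries, and let $q_j\in L^\infty(\Omega_j)$. Denote by $M_{j,\Gamma}(\lambda)$ the Dirichlet-to-Neumann maps with Dirichlet data supported in $\Gamma$ and Neumann data observed on $\Gamma$. Our main result, Theorem~\ref{thm:main}, states that
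\[
 M_{1,\Gamma}(\lambda)=M_{2,\Gamma}(\lambda)\ \text{ for one }\lambda
 \qquad\Longrightarrow\qquad \Omega_1=\Omega_2\ \text{ and }\ q_1=q_2 .
\]
There is no condition on the size or shape of $\Gamma$. Theorem~\ref{thm:cond} shows that a Lipschitz conductivity on a bounded domain is likewise determined by measurements on $\Gamma$. Both results follow from a local statement, Theorem~\ref{thm:green}: a Green kernel, known on an arbitrarily small ball, determines the coefficient on the whole connected set on which it is defined.

When all energies are available, coefficients can be recovered by the boundary control method \cite{BK92}. At one energy the question is the local data version of Calder\'on's problem \cite{C80}. For bounded domains and data on the entire boundary, uniqueness of bounded potentials is due to \cite{SU87,NSU88} for $n\ge3$ and to \cite{B08,BIY15} for $n=2$; for Lipschitz conductivities see \cite{HT13,CR16} and, in the plane, \cite{AP06}. Local data were treated for $n=2$ and more regular potentials in \cite{IUY10,IY12}. For $n\ge3$ the known results long required geometric conditions on the boundary \cite{KSU07,I07} or knowledge of the potential near all of it \cite{AU04}; see the survey \cite{KS14}, and \cite{LU10} for compactly supported potentials in a slab.

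The closest earlier works are three papers of 2026. G.~Uhlmann and Y.~Wang \cite{UW26} recover, for $n=3$ and under additional assumptions, the potential near a boundary point from local data. The preprint \cite{O26} proves that one boundary patch determines a smooth metric on a compact manifold of dimension at least three. L.~Chen, Y.~Jiang, H.~Liu and L.~Tao \cite{CJLT26} determine smooth real potentials on such manifolds. The last two results concern smooth coefficients in a compact setting, whereas here no derivative of the potential and no compactness is available. As far as we know, Theorem~\ref{thm:main} is new already for continuous potentials on a ball in $\R^3$, and also for exterior domains when $\Gamma$ is the whole boundary.

The proof does not use complex geometrical optics solutions. The two Green kernels combine to one function $K(x,y)$ which solves the first equation in $x$ and the second in $y$. The two operators commute, however rough their coefficients are, and therefore $K$ is subject to a Hartogs phenomenon. We use it to continue $K$ up to the diagonal with a weak growth bound. A Carleman estimate for the pair $\Delta_x,\Delta_y$ then shows that the singularity on the diagonal is weaker than that of a dipole, and this forces the coefficients to agree.

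Continuation of Green kernels was used for real analytic coefficients in \cite{LTU03}. To our knowledge, the idea of replacing analyticity by the continuation of a mixed kernel towards the diagonal is due to \cite{O26}, and we claim no priority for it; a local continuation method also appears in \cite{CJLT26}. No result of these papers is used below. Lemma~\ref{lem:hartogs} is modelled on Ehrenpreis' proof of Hartogs' theorem \cite{E61} and on the theory of separately analytic functions \cite{S69}. Lemma~\ref{lem:carleman} combines a multiplier of Morawetz type with an argument related to estimates for conformal Killing tensors \cite{GK80,DS11}.

\section{Preliminaries}

Throughout, $n\ge2$. We write $B(x,r)$ for open balls, $B_r=B(0,r)$, and $X^2=X\times X$. A \emph{Lipschitz domain} is a connected open set $\Omega\subset\R^n$, not necessarily bounded, which near each boundary point is the region above a Lipschitz graph. On $\Omega$ we consider
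\begin{equation}\label{L}
 \cL=-\Div\gamma\nabla+q
\end{equation}
in two cases. In the \emph{Schr\"odinger case}, $\gamma=1$ and $q\in L^\infty(\Omega)$ is complex valued. In the \emph{conductivity case}, $\Omega$ is bounded, $q=0$, and $\gamma$ is a positive Lipschitz function on $\overline\Omega$. Let $A$ be the Dirichlet realization of $\cL$ in $L^2(\Omega)$. For $\lambda$ in the resolvent set $\rho(A)$, the map $\cL-\lambda:H^1_0(\Omega)\to H^{-1}(\Omega)$ is an isomorphism.

\begin{definition}\label{def:DN}
Let $B_\Gamma$ be an open ball centred at a point of $\partial\Omega$, let $\Gamma=\partial\Omega\cap B_\Gamma$, and let $\lambda\in\rho(A)$. If $g,g'$ are the traces of functions $f,f'\in H^1(\R^n)$ with compact support in $B_\Gamma$, the \emph{local Dirichlet-to-Neumann map} is given by
\[
 \langle M_\Gamma(\lambda)g,g'\rangle=\int_\Omega\big(\gamma\nabla u\cdot\nabla f'+(q-\lambda)uf'\big)\,dx,
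\]
where $u\in f+H^1_0(\Omega)$ solves $\cL u=\lambda u$.
\end{definition}

Thus $M_\Gamma(\lambda)g=\gamma\partial_\nu u|_\Gamma$ in the weak sense. In the setting of \cite{BR16} this is the compression of $M(\lambda)$ to $\Gamma$.

In the rest of this section and in Section~\ref{sec:cont} we consider two operators
\[
 P_j=-\Delta+b_j\cdot\nabla+c_j,\qquad j=1,2,
\]
with bounded measurable complex coefficients on $\R^n$. On functions of $(x,y)\in\R^{2n}$ we let $P_1$ act in $x$ and $P_2$ in $y$. A \emph{joint solution} in an open subset of $\R^{2n}$ is a function $K\in H^2_{\rm loc}$ with $P_1K=P_2K=0$. We use the following standard facts.

\smallskip
(a) \emph{Regularity.} Since $P_1+P_2$ is elliptic, a joint solution in $B(p,2\delta)$, $\delta\le1$, is of class $C^1$ and
\begin{equation}\label{interior}
 \sup_{B(p,\delta)}\big(|K|+\delta|\nabla K|\big)+\delta^{2-n}\|\nabla^2K\|_{L^2(B(p,\delta))}\le C\delta^{-n}\|K\|_{L^2(B(p,2\delta))}.
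\end{equation}
Differentiating $P_1K=0$ in $y$ and $P_2K=0$ in $x$, we see that $\Delta_x\nabla_yK$, $\Delta_y\nabla_xK$ and then $\Delta_x\Delta_yK$ belong to $L^2_{\rm loc}$. Hence $K$ lies locally in the Hilbert tensor product $H^2\otimes H^2$, on which $P_1P_2=P_2P_1$.

(b) \emph{Unique continuation.} If two joint solutions are defined near a path and agree near one of its points, they agree near the whole path. This is the unique continuation property of $P_1+P_2$; see \cite[Chapter~VIII]{H63}.

(c) \emph{M\"obius invariance.} Let $\iota$ be a M\"obius transformation with conformal factor $J=|\iota'|$. Away from the pole, the Kelvin transform $u\mapsto J^{(n-2)/2}u\circ\iota$ turns $P_ju=0$ into an equation of the same form. The new coefficients are bounded by $J\|b_j\|_\infty$ and $J^2\|c_j\|_\infty+C|\nabla J|\,\|b_j\|_\infty$. We always apply the same transformation in $x$ and $y$.

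(d) \emph{Weights.} We call a real function $\phi\in C^\infty(\R^n)$ a \emph{weight} for $P_j$ on a bounded open set $X$ if
\begin{equation}\label{weight}
 \|e^{\sigma\phi}u\|_{L^2}\le\|e^{\sigma\phi}P_ju\|_{L^2},\qquad u\in H^2_0(X),\quad\sigma\ge1 .
\end{equation}
Adding a constant or multiplying by a number $\geq1$ preserves this property. Suppose that $\psi$ is smooth and $\nabla\psi\neq0$ on $\overline X$. By H\"ormander's Carleman estimate \cite[Chapter~VIII]{H63}, a large multiple of $e^{\alpha\psi}$ is a weight on $X$ if $\alpha$ is large. If the Hessian of $\psi$ is positive definite, a large multiple of $\psi$ itself is a weight.

\smallskip
All continuation arguments below rest on the next lemma. Here $E_\delta$ is the open $\delta$-neighbourhood of $E$, and $\pi(x,y)=y$.

\begin{lemma}\label{lem:hartogs}
Let $\phi_1$ be a weight for $P_1$ on $X$, let $\phi_2$ be a weight for $P_2$ on $Y$, and put $\phi(x,y)=\phi_1(x)+\phi_2(y)$. Let $Z$ be a relatively closed subset of an open set $\cR\subset\R^{2n}$, and let $K$ be a joint solution in $\cR\setminus Z$. Assume that
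\[
 E=Z\cap\{\phi\ge-1\}
\]
is a compact subset of $\cR\cap(X\times Y)$. Let $\delta\in(0,1)$ be so small that $E_{3\delta}\subset\cR\cap(X\times Y)$ and $|\phi|,|\nabla\phi|,|\nabla^2\phi|\le1/(10\delta)$ on $X\times Y$. Then the following assertions hold.
\begin{enumerate}
\item There is a joint solution $K'$ in $\cR\cap\{\phi>1\}$ which equals $K$ at all points with $\dist(y,\pi E)>2\delta$.
\item If $\cR=X\times Y\subset B_1^2$, $|K|\le N$, and $\phi\le4$ on $E$, then $\|K'\|_{L^2}\le C\delta^{-5}N$, where $C$ depends only on $n$ and on bounds for the coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth function $\chi$ with $\chi=0$ on $E_\delta$, $\chi=1$ outside $E_{2\delta}$, and $|\nabla^k\chi|\le C_k\delta^{-k}$. Let $\theta=\theta_0\circ\phi$, where $\theta_0$ is smooth, vanishes on $(-\infty,-1/2]$ and equals $1$ on $[0,\infty)$. Put $g_j=\theta P_j(\chi K)$ in $\cR\cap\{\phi>-1\}$ and $g_j=0$ elsewhere. The $\delta$-ball around any point of $\supp g_j$ lies in $E_{3\delta}\setminus Z$. By (a),
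\[
 g_1\in L^2(X)\otimes H^2_0(Y),\qquad g_2\in H^2_0(X)\otimes L^2(Y),
\]
and
\[
 f:=P_2g_1-P_1g_2=[P_2,\theta]P_1(\chi K)-[P_1,\theta]P_2(\chi K)
\]
is an $L^2$-function supported in $\{\phi\le0\}$. With $\|\cdot\|_\sigma=\|e^{\sigma\phi}\cdot\|_{L^2}$ we therefore have $\|f\|_\sigma\le\|f\|_{L^2}$.

By \eqref{weight} and ellipticity, $P_1$ is injective on $H^2_0(X)$ and has closed range. Let $\Pi_\sigma$ be the orthogonal projection onto this range in $L^2(X,e^{2\sigma\phi_1}dx)$, and let $S_\sigma=P_1^{-1}\Pi_\sigma$. Both operators are contractions in this space. They act in $x$ and hence commute with $P_2$. For $w_\sigma=S_\sigma g_1$ and $r_\sigma=g_1-P_1w_\sigma=(1-\Pi_\sigma)g_1$ we obtain
\[
 P_2w_\sigma=g_2+S_\sigma f,\qquad P_2r_\sigma=(1-\Pi_\sigma)f .
\]
Applying \eqref{weight} in $y$ to $r_\sigma$, we conclude
\begin{equation}\label{resid}
 \|P_jw_\sigma-g_j\|_\sigma\le\|f\|_{L^2},\qquad j=1,2,\quad \sigma\ge1 .
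\end{equation}
Let $\sigma_k=1+k\delta$. Then \eqref{weight} in $x$ gives
\[
 \|w_{\sigma_{k+1}}-w_{\sigma_k}\|_{\sigma_k}\le\|r_{\sigma_k}\|_{\sigma_k}+\|r_{\sigma_{k+1}}\|_{\sigma_k}\le3\|f\|_{L^2}.
\]
Hence the functions $w_{\sigma_k}$, extended by zero, converge in $L^2(\{\phi>1\})$ to a function $w$ with $\|w\|_{L^2}\le\|g_1\|_1+C\delta^{-1}\|f\|_{L^2}$. By \eqref{resid} and ellipticity of $P_1+P_2$, they also converge in $H^2_{\rm loc}$, and $P_jw=g_j$ in $\{\phi>1\}$. So $K'=\chi K-w$ is a joint solution. If $\dist(y,\pi E)>2\delta$, then $\chi(\cdot,y)=1$ and $g_1(\cdot,y)=0$, so that $w(\cdot,y)=0$. This proves (i). In the situation of (ii), \eqref{interior} gives $\|g_1\|_1+\|f\|_{L^2}\le C\delta^{-4}N$, and the bound follows.
\end{proof}

\section{Continuation of joint solutions to the diagonal}\label{sec:cont}

Let $\cD=\{(x,y):x=y\}$ and fix the exponent
\[
 \kappa=n-\tfrac65 ,
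\]
which lies between the orders of a monopole and a dipole. This section is devoted to the following result.

\begin{proposition}\label{prop:ext}
Let $B$ be an open ball, $x_*\in\partial B$, and let $V$ be an open neighbourhood of $x_*$. Let $K$ be a joint solution in
\[
 \{(x,y)\in V^2\setminus\cD:\ x\in B\ \text{or}\ y\in B\}
\]
with $|K(x,y)|\le C|x-y|^{-\kappa}$. Then there is a ball $O$ centred at $x_*$ such that the restriction of $K$ to $O^2$ extends to a joint solution in $O^2\setminus\cD$, and the extension satisfies
\begin{equation}\label{nodipole}
 \iint_{O^2\cap\{|x-y|<r\}}|K|\,dx\,dy\le Cr^{11/10},\qquad r>0 .
\end{equation}
\end{proposition}

By (c), the conclusion may be proved after a M\"obius transformation. We use this freedom to confine the possible singularities of $K$ to a thin tube. With the last coordinate vector $e_n$, put
\[
 \cC=\overline{B(e_n,1)},\qquad Z(r)=\{(x,y)\in\cC^2:|x-y|\le r\}.
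\]

\begin{lemma}\label{lem:thin}
Let $K$ be as in Proposition~\ref{prop:ext} and $0<\eps<1/10$. There is a M\"obius transformation which maps $x_*$ to $0$ and the complement of $B$ in $\R^n\cup\{\infty\}$ onto $\cC$, and after which the following holds. The coefficients are bounded on $B_1$ independently of $\eps$, and $K$ extends from $B_{1/2}^2\setminus(\cD\cup\cC^2)$ to a joint solution in $B_{1/2}^2\setminus(\cD\cup Z(4\eps))$ with $|K|\le C_\eps|x-y|^{-\kappa}$.
\end{lemma}

\begin{proof}
After a first transformation, independent of $\eps$, we have $B=\{x_n<0\}$, $x_*=0$ and $V=B_5$.

\emph{Step 1.} Let $X=B_{1/2}$, $\Sigma=\{1<|y|<4\}$ and $\Sigma'=\{2<|y|<3\}$. Put $\cR=X\times\Sigma$ and $Z=\cR\cap\{x_n\ge0,\ y_n\ge0\}$. Choose a smooth function $m:S^{n-1}\to[0,1]$ whose critical points lie in the open lower hemisphere, for instance a height function composed with a suitable diffeomorphism. Let
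\[
 \psi_1(x)=-x_n-\tfrac12|x|^2,\qquad \psi_2(y)=m(y/|y|)-2\big(|y|-\tfrac52\big)^2,
\]
with $\psi_2$ smoothed near $0$. Then $\nabla\psi_1\ne0$ on $\overline X$, and $\nabla\psi_2\ne0$ on the closure of a bounded neighbourhood $Y$ of $\overline\Sigma\cap\{y_n\ge0\}$. Moreover, $\psi_2\ge-1/2$ on $\Sigma'$ and $\psi_2\le-3$ on $\partial\Sigma$.

Choose $\alpha$, $N_2$, $N_1$ large, in this order. By (d), $\phi_2=N_2(e^{\alpha\psi_2}-e^{-\alpha})$ and $\phi_1=N_1(e^{\alpha\psi_1}-1)$ are weights on $Y$ and $X$. They satisfy $\phi_2\ge2$ on $\Sigma'$, $\phi_2\le-2$ on $\partial\Sigma$, $\phi_1\le0$ on $\{x_n\ge0\}$, and $\phi_1\le-2-\max_{\overline\Sigma}\phi_2$ on $\partial X\cap\{x_n\ge0\}$. Hence Lemma~\ref{lem:hartogs} applies. Since $\phi_1(0)=0$, it gives a joint solution in $B_c\times\Sigma'$ for some $c\in(0,1/2)$, which equals $K$ for $y_n<-1$. The set $(B_c\times\Sigma')\setminus Z$ is connected, so this solution extends $K$. Exchanging the variables, we also extend $K$ to $\Sigma'\times B_c$.

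\emph{Step 2.} For $0<\vartheta<c/2$ the map
\[
 \iota(x)=2e_n-2\vartheta\,\frac{x+\vartheta e_n}{|x+\vartheta e_n|^2}
\]
fixes $0$ and takes $\{x_n\ge0\}\cup\{\infty\}$ onto $\cC$. Its inverse is $\vartheta$ times a fixed map with pole $2e_n$. By (c), the transformed coefficients are thus bounded on $B_1$ uniformly in $\vartheta$. Fix $\vartheta$ so small that $\iota$ maps $\{|x|\ge c\}$ into $B(2e_n,\eps/2)$, and pass to the new coordinates.

Let $\cR=(\iota(B_3)\cap B_3)^2$, and set the coefficients equal to zero outside $\iota(B_3)\cap B_3$. Let $Z\subset\cD\cup\cC^2$ be the part of $\cR$ where $K$ has not been defined. If $(x,y)\in Z$ and $|x-y|\ge\eps$, then one of the two points lies in $\iota(B_c)$, and by Step~1 the other lies in $\iota(\overline{B_2})$. Hence $Z\cap\{|x-y|\ge\eps\}$ is a compact subset of $\cR$. For a unit vector $\nu$ and large $N$, the function
\[
 \phi=N\big(\nu\cdot(x-y)+\tfrac{\eps}{20}(|x|^2+|y|^2)-2\eps\big)
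\]
is a sum of weights on $X=Y=B_3$, and $\phi\ge-1$ implies $|x-y|\ge\eps$ in $B_3^2$. Lemma~\ref{lem:hartogs} gives a joint solution $K_\nu$ in $\cR\cap\{\nu\cdot(x-y)>3\eps\}$ which equals $K$ for $y_n<-1$.

For $(x,y)\in B_1^2$ consider the path $(x-se_n,y-se_n)$, $0\le s\le2$. It stays in $\cR$, preserves $x-y$, and ends in $\{y_n<-1\}$. It avoids $\cC^2$ if its initial point does. By (b), in $B_1^2$ the functions $K_\nu$ agree with each other, and they agree with $K$ outside $\cC^2$. They extend $K$ to $B_1^2\cap\{|x-y|>3\eps\}$, and the asserted bound follows by compactness.
\end{proof}

Next we shrink the tube. From now on let
\[
 \psi(x)=\tfrac14|x|^2-x_n,\qquad \Psi(x,y)=\tfrac12\big(\psi(x)+\psi(y)\big).
\]
Then $\psi(x)\le-|x|^2/4$ on $\cC$ and $1/2\le|\nabla\psi|\le3/2$ on $B_1$. For a large parameter $\tau$ put
\[
 \varrho(x,y)=-\log|x-y|-\tau\Psi(x,y),
\]
with $\varrho=+\infty$ on $\cD$. The following lemma continues joint solutions across the level sets of $\varrho$. It is essential that the gain in $\varrho$ is only polynomially small in $\tau$.

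\begin{lemma}\label{lem:local}
There are $\tau_0$ and $C$, depending only on $n$ and on bounds for the coefficients, with the following property. Let $\tau\ge\tau_0$, $p=(x_0,y_0)\in B_{1/2}^2$ and $0<r=|x_0-y_0|\le\tau^{-20}$. Let $K$ be a joint solution with $|K|\le N$ in
\[
 \cG_p=B(p,1/\tau)\cap\{\varrho<\varrho(p)-\tau^{-8}\}.
\]
Then there is a joint solution $K_p$ in $B(p,\tau^{-7}r)$ which satisfies $|K_p|\le r^{-C}N$ and equals $K$ at the points of $\cG_p$.
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Put $\theta=-\nabla\psi(x_0)/|\nabla\psi(x_0)|$ and $R=2/(\tau|\nabla\psi(x_0)|)$, so that $1/\tau\le R\le4/\tau$. Substitute $x=\iota(\xi)$, $y=\iota(\eta)$, where
\[
 \iota(\xi)=x_0+R\Big(\frac{\theta+\xi}{|\theta+\xi|^2}-\theta\Big),\qquad \xi\in X:=B_{\tau^{-2}} .
\]
The image of $X^2$ lies in $B(p,1/\tau)$. By (c), the new coefficients are uniformly bounded. We omit the constant power of $R$ in the Kelvin transform. Since $|x-y|=R|\xi-\eta|/(|\theta+\xi||\theta+\eta|)$, we have
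\[
 \varrho=-\log|\xi-\eta|-H(\xi)-H(\eta)+\text{const},
\]
where $H(\xi)=\frac\tau2(\psi(\iota(\xi))-\psi(x_0))-\log|\theta+\xi|$. Let $\mu=\tau R^2/8\in[1/(8\tau),2/\tau]$. Taylor expansion gives, uniformly in $\tau$,
\begin{equation}\label{taylor}
 H(\xi)=Q(\xi)+\tfrac\mu2|\xi|^2+O(|\xi|^3),\qquad Q(\xi):=\tfrac{1+\mu}2|\xi|^2-(\theta\cdot\xi)^2 .
\end{equation}
The point $p$ corresponds to $(0,-a\nu)$, where $|\nu|=1$ and $\tau r/8\le a\le2\tau r\le2\tau^{-19}$.

\emph{Step 2: weights.} We claim that $\tau^6(\pm\nu\cdot\xi/a+Q(\xi))$ are weights on $X$. It suffices to treat the upper sign. Let $\sigma\ge\tau^6$, $k=\sigma/a$ and $\varphi=k\,\nu\cdot\xi+\sigma Q$, so that $\nabla\varphi=k(\nu+O(a))$. We have $-e^{\varphi}\Delta e^{-\varphi}=T_++T_-$ with the symmetric and antisymmetric parts
\[
 T_+=-\Delta-|\nabla\varphi|^2,\qquad T_-=2\nabla\varphi\cdot\nabla+\Delta\varphi .
\]
Let $v\in C_c^\infty(X)$ and $\cE^2=\|\nabla v\|^2+k^2\|v\|^2$, with norms in $L^2$. From the form of $T_\pm$,
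\begin{equation}\label{Tpm}
 \big|\|\nabla v\|^2-k^2\|v\|^2\big|\le k^{-1}\|T_+v\|\,\cE+Ca\cE^2,\qquad
 \|\partial_\nu v\|\le k^{-1}\|T_-v\|+Ca\cE .
\end{equation}
As $\varphi$ is quadratic,
\[
 \frac{([T_+,T_-]v,v)}{4\sigma}=(1+\mu)\big(\|\nabla v\|^2+\|v\nabla\varphi\|^2\big)-2\|\partial_\theta v\|^2-2\|v\,\partial_\theta\varphi\|^2 .
\]
Put $\alpha=(\theta\cdot\nu)^2$. Then $\|\partial_\theta v\|^2\le(1-\alpha)\|\nabla v\|^2+3\|\partial_\nu v\|\cE$ and $\|v\,\partial_\theta\varphi\|^2\le\alpha k^2\|v\|^2+Ca\cE^2$. So the right-hand side is at least
\[
 (\mu-Ca)\cE^2+(2\alpha-1)\big(\|\nabla v\|^2-k^2\|v\|^2\big)-6\|\partial_\nu v\|\cE .
\]
Using \eqref{Tpm} and $\sigma/k=a$, we obtain for large $\tau$
\begin{align*}
 \|(T_++T_-)v\|^2&\ge\|T_+v\|^2+\|T_-v\|^2+4\sigma(\mu-Ca)\cE^2-Ca\big(\|T_+v\|+\|T_-v\|\big)\cE\\
 &\ge\sigma\mu\,\cE^2\ge\tfrac18\tau^5\cE^2 .
\end{align*}
The conjugated lower order terms have norm at most $C\cE$. This proves the claim.

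\emph{Step 3: continuation.} We apply Lemma~\ref{lem:hartogs} with $\cR=X^2$, $Z=\cR\cap\{\varrho\ge\varrho(p)-\tau^{-8}\}$ and
\[
 \phi=3+\tau^6\Big(\frac{\nu\cdot(\xi-\eta)}a-1+Q(\xi)+Q(\eta)\Big).
\]
On $Z$ we have, by \eqref{taylor} and for large $\tau$,
\[
 \frac{|\xi-\eta|}a\le e^{\tau^{-8}+H(-a\nu)-H(\xi)-H(\eta)}\le1+3\tau^{-8}-Q(\xi)-Q(\eta)-\tfrac\mu4\big(|\xi|^2+|\eta|^2\big).
\]
Thus $\phi\le4-\tau^5(|\xi|^2+|\eta|^2)/32$ on $Z$. It follows that $|\xi|^2+|\eta|^2\le160\tau^{-5}$ on $E$, so $E$ is a compact subset of $\cR$. We may take $\delta=r^2$, and we obtain $K'$ with $\|K'\|_{L^2}\le Cr^{-10}N$. The preimage of $B(p,2\tau^{-7}r)$ lies within distance $C\tau^{-7}a$ of $(0,-a\nu)$, and there $\phi>2$. By \eqref{interior}, $K'$ gives a joint solution $K_p$ with the required bound.

Let $(\xi,\eta)\notin Z$ be a point of this preimage. Along the path $(\xi,\eta-s\nu)$, $0\le s\le\tau^{-2}/2$, the function $\phi$ increases. The derivative of $\log|\xi-\eta+s\nu|$ is at least $\tau^2/2$, so $\varrho$ decreases. At the end of the path $K'=K$ locally, by Lemma~\ref{lem:hartogs}~(i). Hence $K'=K$ at $(\xi,\eta)$ by (b).
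\end{proof}

\begin{lemma}\label{lem:diag}
If $\eps$ in Lemma~\ref{lem:thin} is chosen sufficiently small, then for some $r_1\in(0,1/2)$ the function $K$ extends from $B_{r_1}^2\setminus(\cD\cup\cC^2)$ to a joint solution in $B_{r_1}^2\setminus\cD$ with
\begin{equation}\label{quasi}
 |K(x,y)|\le C\exp\big(C\big|\log|x-y|\big|^{21}\big).
\end{equation}
\end{lemma}

\begin{proof}
Set the coefficients equal to zero outside $B_1$. Then the constants in Lemma~\ref{lem:local} do not depend on $\eps$. For $1/200\le d\le1/100$ let $\cW_d=B_{1/2}^2\cap\{\Psi>-d\}$, and note that $\cW_d\cap\cC^2\subset B_{1/3}^2$. Suppose that $K$ has been extended to $\cW_d\setminus(\cD\cup Z(e^{-s}))$ with $|K|\le N|x-y|^{-\kappa}$. We claim that, if $s$ is large, the same holds with $(s,d,N)$ replaced by
\begin{equation}\label{step}
 \big(s+1,\ d-4s^{-2},\ N\exp(Cs^{20})\big).
\end{equation}
The lemma follows from this claim. Indeed, choose a large integer $s_0$ with $\sum_{s\ge s_0}4s^{-2}\le1/200$, take $4\eps\le e^{-s_0}$, and iterate from $s=s_0$, $d=1/100$.

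To prove the claim, let $\tau=s^2$ and $Z_\sigma=Z(e^{-s})\cap\{\varrho\ge\sigma\}\cap\cW_d$. Since $\Psi\le0$ on $\cC^2$, the function $K$ is given in $\cW_d\setminus(\cD\cup Z_s)$. Assume that it has been extended to $\cW_d\setminus(\cD\cup Z_\sigma)$ with $|K|\le N'|x-y|^{-\kappa}$, where
\[
 s\le\sigma\le\sigma_*:=s+\tau d-3 .
\]
Let $p=(x_0,y_0)\in Z_\sigma\setminus Z_{\sigma+\tau^{-8}}$ and $r=|x_0-y_0|$. From $\tau\Psi(p)=-\log r-\varrho(p)$ we get $e^{-\tau}\le r\le e^{-s}\le\tau^{-20}$ and $\Psi(p)\ge-d+2/\tau$. Hence $\cG_p\subset\cW_d\cap\{\varrho<\sigma\}$, and $|x-y|\ge e^{-2\tau}$ on $\cG_p$. Lemma~\ref{lem:local} gives $K_p$ with $|K_p|\le e^{C\tau}N'$.

We check that the restrictions of the $K_p$ to the balls $\cB_p=B(p,\tau^{-7}r/10)$ fit together. Starting from $(x,y)\in\cB_p$, move one of the two points directly away from the other by the distance $\tau^{-7}r/2$. This path stays in $B(p,\tau^{-7}r)$, where $|\nabla\varrho|\le3/(2r)$. Along it $\varrho$ decreases at a rate of at least $9/(10r)$. At its end $\varrho\le\varrho(p)-\frac3{10}\tau^{-7}$, so it ends in $\cG_p$.

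If $(x,y)\notin Z_\sigma$, the path can be chosen outside $Z_\sigma$: the conditions $\varrho<\sigma$ and $|x-y|>e^{-s}$ are preserved, and if one of the points lies outside $\cC$ we keep that point fixed. By (b), $K_p=K$ in $\cB_p\setminus Z_\sigma$. If $(x,y)\in\cB_p\cap\cB_{p'}$, the radii of the two balls differ by a factor $1+O(\tau^{-7})$. The same path then also stays in the domain of $K_{p'}$ and ends in $\cG_{p'}$. Hence $K_p=K_{p'}$ in $\cB_p\cap\cB_{p'}$.

We have thus increased $\sigma$ by $\tau^{-8}$ at the cost of a factor $e^{C\tau}$ in the bound. After at most $\tau^9$ steps we reach $\sigma\ge\sigma_*$. On $Z_{\sigma_*}\cap\{\Psi>-d+4/\tau\}$ we have $-\log|x-y|\ge\sigma_*+\tau\Psi>s+1$. This proves \eqref{step}.
\end{proof}

It remains to improve \eqref{quasi} to \eqref{nodipole}. We use the coordinates $x=z+t$, $y=z-t$, and write $t=r\omega$ with $r=|t|$. Then
\[
 \Delta:=\Delta_z+\Delta_t=2(\Delta_x+\Delta_y),\qquad \square:=\nabla_z\cdot\nabla_t=\Delta_x-\Delta_y ,
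\]
and $\nabla$ denotes the gradient in $(z,t)$.

\begin{lemma}\label{lem:carleman}
For $\tau\geq1$ and $h_1>0$ put $\beta=\tau^{-92}$, $h(z)=h_1e^{-\tau\psi(z)}$, and
\[
 W=r^{-1/4}\min\big\{1,(r/h(z))^{\tau^{22}}\big\},\qquad \|f\|_W=\|Wf\|_{L^2(dz\,dt)} .
\]
There are $\tau_0$ and $C$, depending only on $n$, such that for $\tau\ge\tau_0$ and all $v\in H^2$ with compact support in $\{|z|<1/2,\ 0<r\le\beta^2\}$,
\[
 \sqrt\tau\,\big(\|v\|_W+\|r\nabla v\|_W\big)\le C\big(\|r\Delta v\|_W+\|r\square v\|_W\big).
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is real and smooth. We drop the index $W$, denote the bracket on the right by $F$, and put $\Lambda=\tau^{23}$, so that $\beta=\Lambda^{-4}$. For $|z|<1$,
\begin{equation}\label{W}
 |\nabla_z\log W|\le2\Lambda,\qquad -\tfrac14\le r\partial_r\log W\le\Lambda .
\end{equation}

\emph{Step 1: a model estimate.} We first show that every $u\in C_c^\infty(\{|z|<1,\ r>0\})$ satisfies
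\begin{equation}\label{model}
 \sqrt\tau\big(\|u\|+\|r\nabla_tu\|\big)\le C\big(\|r\square u\|+\|r^2\nabla_z\Delta_tu\|+\tau\|r^2\Delta_tu\|\big).
\end{equation}
Let $m=n/2-1/4$. By \eqref{W}, $\Div_t(tW^2)\ge2mW^2$. Integration by parts gives the Hardy inequality
\begin{equation}\label{hardy}
 \|(k-r\partial_r)u\|\ge(k+m)\|u\|,\qquad k\in\R .
\end{equation}
Let $\cH_\ell$ be the space of spherical harmonics of degree $\ell$ in $\omega$; an index $\ell$ on a function denotes its component in $\cH_\ell$. Define $g$ by
\[
 g_\ell=(r\partial_r+\ell+n-2)u_\ell .
\]
Then $(r\partial_r-\ell)g_\ell=(r^2\Delta_tu)_\ell$, and \eqref{hardy} yields
\begin{equation}\label{g}
 \sum_\ell(\ell+1)^2\|g_\ell\|^2\le C\|r^2\Delta_tu\|^2,\qquad \|\nabla_zg\|\le C\|r^2\nabla_z\Delta_tu\| .
\end{equation}
Put $f=\omega\cdot\nabla_zg-r\square u$. We claim that
\begin{equation}\label{mode}
 \sqrt\tau\,\|u_\ell\|\le C\big((\ell+1)^{-1}\|f_{\ell+1}\|+\tau\|g_\ell\|\big),\qquad\ell\ge0 .
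\end{equation}
Since $\|u\|^2+\|r\nabla_tu\|^2\le C\sum_\ell(\ell+1)^2\|u_\ell\|^2+C\|g\|^2$, the estimates \eqref{g} and \eqref{mode} imply \eqref{model}.

Let $k_\ell=\ell+n-2-m=\ell+n/2-7/4$. If $k_\ell<0$, then $\ell=0$ and $n\le3$. In that case \eqref{hardy} with $k=2-n$ gives $\|u_0\|\le4\|g_0\|$, and \eqref{mode} holds. We may therefore assume $k_\ell\ge1/4$, that is, $2\ell+n\ge4$.

Let $\zeta=e'+ie''$ with orthonormal $e',e''\in\R^n$. Then $(\zeta\cdot\omega)^\ell\in\cH_\ell$. Write $[u]_\ell=\int_{S^{n-1}}u\,(\zeta\cdot\omega)^\ell d\omega$. By Schur's lemma, the mean over the $O(n)$-orbit of $\zeta$ satisfies
\begin{equation}\label{schur}
 \int|[u]_\ell|^2d\zeta=\alpha_\ell\|u_\ell\|^2_{L^2(S^{n-1})},\qquad \alpha_\ell=\frac{\|(\zeta\cdot\omega)^\ell\|^2_{L^2(S^{n-1})}}{\dim\cH_\ell}.
\end{equation}
As $|\zeta\cdot\omega|\le1$ and $\dim\cH_\ell$ is nondecreasing, $\alpha_{\ell+1}\le\alpha_\ell$.

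For $Y\in\cH_\ell$ we have, at $r=1$,
\[
 \nabla_\omega Y-(\ell+n-2)\omega Y=\nabla_t(r^{2-n-\ell}Y)=\nabla_t(r^\ell Y)-(2\ell+n-2)\omega Y .
\]
The middle expression shows that the components of this vector lie in $\cH_{\ell+1}$, while those of $\nabla_t(r^\ell Y)$ have degree $\ell-1$. Moreover, $[\omega Y]_{\ell+1}=\frac{\ell+1}{2\ell+n}\zeta[Y]_\ell$, because $t_jp-\frac{|t|^2}{2\ell+n}\partial_jp$ is harmonic for every homogeneous harmonic polynomial $p$ of degree $\ell+1$. Now
\[
 r\nabla_tu=\omega g+\sum_\ell\big(\nabla_\omega u_\ell-(\ell+n-2)\omega u_\ell\big).
\]
Taking the divergence in $z$ and applying $[\,\cdot\,]_{\ell+1}$, we find
\begin{equation}\label{killing}
 d_\ell\,\zeta\cdot\nabla_z[u]_\ell=[f]_{\ell+1},\qquad d_\ell=(\ell+1)\frac{2\ell+n-2}{2\ell+n}\ge\frac{\ell+1}2 .
\end{equation}

Fix $s>0$ and let $U(z)$ be the value of $r^m[u]_\ell$ at $r=sh(z)$. Since $(r\partial_r+m)[u]_\ell=[g]_\ell-k_\ell[u]_\ell$, it follows from \eqref{killing} that
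\[
 TU:=\zeta\cdot\nabla U-\tau k_\ell(\zeta\cdot\nabla\psi)U=r^m\big(d_\ell^{-1}[f]_{\ell+1}-\tau(\zeta\cdot\nabla\psi)[g]_\ell\big)\big|_{r=sh(z)} .
\]
The Hessian of $\psi$ is $\frac12I$, so $[T^*,T]=2\tau k_\ell\ge\tau/2$ in $L^2(dz)$. Hence $\frac\tau2\int|U|^2dz\le\int|TU|^2dz$. We average this inequality over $\zeta$ using \eqref{schur}, and integrate it against $\min\{1,s^{2\tau^{22}}\}\,ds/s$. For fixed $z$ we have $W^2dt=r^{2m}\min\{1,s^{2\tau^{22}}\}\,d\omega\,ds/s$, so the result is \eqref{mode}.

\emph{Step 2: derivatives in $z$.} Integrating $W^2r^2w\Delta w$ by parts and using \eqref{W}, we obtain
\begin{equation}\label{cacc}
 \|r\nabla w\|\le C\big(\Lambda\|w\|+\|r^2\Delta w\|\big),\qquad w\in C_c^\infty(\{|z|<1,\ 0<r<1\}).
\end{equation}
Next, direct differentiation gives the identity
\begin{align*}
 |\nabla_zv|^2+2(t\cdot\nabla_zv)\square v={}&\Div_t\big((t\cdot\nabla_zv)\nabla_zv\big)\\
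 &+\Div_z\big((t\cdot\nabla_zv)\nabla_tv-(\nabla_tv\cdot\nabla_zv)\,t\big).
\end{align*}
Multiply by $W^2$ and integrate. The first term on the right contributes
\[
 -\int r\partial_r(W^2)\,(\omega\cdot\nabla_zv)^2\le\tfrac12\|\nabla_zv\|^2,
\]
and the second contributes at most $C\Lambda\|r\nabla_tv\|\|\nabla_zv\|$. Together with \eqref{cacc} this gives
\begin{equation}\label{mora}
 \|\nabla_zv\|\le C\big(F+\Lambda^2\|v\|\big).
\end{equation}

\emph{Step 3: smoothing.} Let $u$ be the mollification of $v$ in $z$ at scale $\beta$. By \eqref{W}, translations in $z$ of length at most $\beta$ change $W$ by a bounded factor. Hence $\|v-u\|\le C\beta\|\nabla_zv\|$. By \eqref{mora}, and by \eqref{cacc} for $w=v-u$,
\[
 \|v-u\|+\|r\nabla(v-u)\|\le C\beta\Lambda^3(F+\|v\|).
\]
Each $z$-derivative placed on the mollifier costs a factor $C/\beta$. Since $r\le\beta^2$ and $\Delta_t=\Delta-\Delta_z$, we get
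\[
 \|r\square u\|\le CF,\qquad \|r\nabla_zu\|+\|r^2\Delta_tu\|+\|r^2\nabla_z\Delta_tu\|\le C\beta(F+\|v\|).
\]
Inserting these bounds into \eqref{model} and using $\tau\le\Lambda$, we arrive at
\[
 \sqrt\tau\big(\|v\|+\|r\nabla v\|\big)\le CF+C\beta\Lambda^4(F+\|v\|)\le C(F+\|v\|).
\]
For large $\tau$ the last term is absorbed on the left.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
We work with the extension from Lemma~\ref{lem:diag}. By \eqref{interior}, the bound \eqref{quasi} also holds for $\nabla K$ when $|z|<r_1/2$ and $r$ is small. As $\cC$ is convex, $z\notin\cC$ implies $(x,y)\notin\cC^2$. Therefore
\begin{equation}\label{known}
 |K|+r|\nabla K|\le Cr^{-\kappa}\qquad\text{if }\dist(z,\cC)\ge r .
\end{equation}
Fix $d\in(0,1/10)$ such that $\cC_d=\cC\cap\{\psi\ge-d\}\subset B_{r_1/2}$, and let $\eta\in(0,1/2)$. Choose $\theta\in C_c^\infty(B_{r_1/2}\cap\{\psi<\eta d\})$ with $\theta=1$ near $\cC_d$. Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We apply Lemma~\ref{lem:carleman} with $h=\beta^2e^{-\tau(\psi+d)}$ to
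\[
 v=\Theta K,\qquad \Theta=\theta(z)\,\chi(r/\beta^2)\,\big(1-\chi(2r/h(z))\big).
\]
On $\supp\Theta$ we have $r\ge r_\tau:=\frac14\beta^2e^{-\tau d(1+\eta)}$, and $r_\tau\ge e^{-\tau}$ for large $\tau$. Moreover, $|\nabla^k\Theta|\le Cr^{-k}$ for $k\le2$. The equations for $K$ give
\[
 r|\Delta v|+r|\square v|\le C(|v|+r|\nabla v|)+C\,\mathbf 1_{\supp\nabla\Theta}\,(|K|+r|\nabla K|).
\]
For large $\tau$ the first term is absorbed. Thus $\|v\|_W$ is bounded by a multiple of the $W$-norm of $|K|+r|\nabla K|$ over $\supp\nabla\Theta$. We split this set into three parts.

Where $h/4\le r\le h/2$, we have $W\le r^{-1/4}2^{-\tau^{22}}$, while $|K|+|\nabla K|\le\exp(C\tau^{21})$. This part contributes $O(1)$.

Where $r\ge\beta^2/4$, which includes all points with $\psi(z)\le-d$, the bound \eqref{quasi} gives a contribution of at most $\exp(C(\log\tau)^{21})=e^{o(\tau)}$.

At the remaining points, $z$ lies in $\supp\nabla\theta\cap\{\psi\ge-d\}$, a fixed compact set disjoint from $\cC$. By \eqref{known}, this part contributes at most $Cr_\tau^{-\alpha}$, where $\alpha=\kappa-n/2+1/4>0$.

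Altogether $\|v\|_W\le\exp(\tau d(1+\eta)\alpha+o(\tau))$. Let $O$ be a ball centred at $0$ on which $\theta=1$ and $\psi>-\eta d$, and put $R=e^{-\tau d(1-\eta)}$. For $z\in O$, $R\le r\le2R$ and large $\tau$ we have $v=K$ and $W=r^{-1/4}$. By the Cauchy--Schwarz inequality,
\[
 \int_O\int_{R<|t|<2R}|K|\,dt\,dz\le CR^{\frac n2+\frac14}\|v\|_W\le R^{\frac n2+\frac14-\alpha\frac{1+\eta}{1-\eta}-o(1)},\qquad R\to0 .
\]
Since $n/2+1/4-\alpha=6/5$, we can fix $\eta$ so small that the exponent exceeds $11/10$ for all small $R$. Summation over dyadic $R$ proves \eqref{nodipole}.
\end{proof}

\section{Borg--Marchenko theory for Schr\"odinger operators:\\ Uniqueness from one energy and one boundary patch}

We now derive the uniqueness theorems from Proposition~\ref{prop:ext}, beginning with Green kernels. Let $D\subset\R^n$ be open, and let $\cL$ be of the form \eqref{L} on $D$, with $\gamma$ positive and locally Lipschitz and with $q\in L^\infty_{\rm loc}(D)$. Locally, $P=\gamma^{-1}\cL$ is of the type considered above.

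\begin{definition}
A \emph{Green kernel} for $\cL$ on $D$ is a symmetric function $G$ on $D^2\setminus\cD$ which is a joint solution for the pair $(P,P)$, such that $|x-y|^\kappa G(x,y)$ is bounded on compact subsets of $D^2$ and
\begin{equation}\label{fund}
 \int_DG(x,y)(\cL u)(x)\,dx=u(y),\qquad u\in C_c^\infty(D),\quad y\in D .
\end{equation}
\end{definition}

No condition is imposed at $\partial D$ or at infinity. The following fact is standard.

\begin{lemma}\label{lem:kernel}
If $\cL:H^1_0(D)\to H^{-1}(D)$ is an isomorphism, then its inverse is given on $C_c^\infty(D)$ by a Green kernel.
\end{lemma}

\begin{proof}
By interior regularity, $F\mapsto(\cL^{-1}F)(x)$ is bounded on $L^{n+1}(D')$ for $x\in D$ and $D'\Subset D$. This defines a kernel $G$. It is symmetric and satisfies \eqref{fund}, so off the diagonal it solves the homogeneous equation in each variable. Let $p=2n/\kappa$. By Sobolev's inequality, $\cL^{-1}$ is bounded from $L^{p'}$ to $L^p$. Let $x\neq y$ lie in a compact subset of $D$, and let $\delta$ be a small fixed multiple of $|x-y|$. For $F$ supported in $B(y,\delta)$, the interior estimate in $B(x,\delta)$ gives $|(\cL^{-1}F)(x)|\le C\delta^{-n/p}\|F\|_{L^{p'}}$. Hence $\|G(x,\cdot)\|_{L^p(B(y,\delta))}\le C\delta^{-n/p}$, and the interior estimate in $B(y,\delta)$ gives $|G(x,y)|\le C\delta^{-\kappa}$. Finally, $G\in H^2_{\rm loc}(D^2\setminus\cD)$ by elliptic regularity.
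\end{proof}

\begin{theorem}\label{thm:green}
Let $D\subset\R^n$ be open and connected, and let $G_j$ be a Green kernel for $\cL_j=-\Div\gamma_j\nabla+q_j$ on $D$, $j=1,2$. Assume that either $\gamma_1=\gamma_2=1$ or $q_1=q_2=0$. If, for some ball $U\subset D$, the coefficients agree on $U$ and $G_1=G_2$ on $U^2\setminus\cD$, then the coefficients agree almost everywhere in $D$ and $G_1=G_2$.
\end{theorem}

\begin{proof}
Consider the largest open set on which the coefficients agree almost everywhere, and let $D_0$ be its component containing $U$. The set $D_0^2\setminus\cD$ is connected, so $G_1=G_2$ on it by unique continuation. Suppose that $D_0\ne D$. Then there is a ball $B\subset D_0$ whose boundary contains a point $x_*\in D\cap\partial D_0$. We obtain a contradiction by showing that the coefficients agree near $x_*$.

The function
\[
 K(x,y)=\begin{cases}G_1(x,y),&y\in B,\\ G_2(x,y),&x\in B,\end{cases}
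\]
is well defined off the diagonal. It is a joint solution for $P_j=\gamma_j^{-1}\cL_j$, because $P_1=P_2$ on $B$. Let $O\Subset D$ and the extension $K$ be as in Proposition~\ref{prop:ext}. By \eqref{nodipole}, the series $\sum_k2^k\iint_{|x-y|<2^{-k}}|K|$ converges. Hence, for almost every $y\in O$,
\begin{equation}\label{small}
 2^k\int_{|x-y|<2^{-k}}|K(x,y)|\,dx\to0,\qquad k\to\infty .
\end{equation}

Fix such a point $y$ and consider the functional $u\mapsto\int K(x,y)(\cL_1u)(x)\,dx$ on $C_c^\infty(O)$. It vanishes if $u=0$ near $y$. So it is unchanged when $u$ is replaced by $\chi_ku$, where $\chi_k$ is a standard cutoff supported in $B(y,2^{-k})$ and equal to $1$ near $y$. If $u(y)=0$, then $|\cL_1(\chi_ku)|\le C2^k$, and the functional vanishes by \eqref{small}. It is therefore a multiple of $u(y)$. Arguing in the same way in the other variable, we obtain $a_1,a_2\in L^1_{\rm loc}(O)$ with
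\[
 \int K(x,y)(\cL_1u)(x)\,dx=a_1(y)u(y),\qquad \int K(x,y)(\cL_2v)(y)\,dy=a_2(x)v(x)
\]
for $u,v\in C_c^\infty(O)$. By \eqref{fund}, $a_1=a_2=1$ on $O\cap B$. Fubini's theorem gives
\[
 \int_Oa_1u\,\cL_2v=\int_Oa_2v\,\cL_1u .
\]
Insert $u=e^{i\xi\cdot x}\varphi$ with $\varphi\in C_c^\infty(O)$, and take $v=e^{-i\xi\cdot x}$ near $\supp\varphi$. Comparing powers of $\xi\in\R^n$, we find, in the sense of distributions,
\[
 a_1\gamma_2=a_2\gamma_1=:a,\qquad 2\nabla a=a\nabla\log(\gamma_1\gamma_2),\qquad \int_O a_1q_2\varphi=\int_O a_2\cL_1\varphi .
\]
Thus $a/\sqrt{\gamma_1\gamma_2}$ is constant on $O$, and its value on $O\cap B$ is $1$. It follows that
\[
 a_2=\sqrt{\gamma_2/\gamma_1}\qquad\text{and}\qquad\cL_1a_2=q_2/a_2\quad\text{in }O .
\]
If $\gamma_1=\gamma_2=1$, this says that $q_1=q_2$ in $O$. If $q_1=q_2=0$, then $a_2-1$ solves $\cL_1(a_2-1)=0$ and vanishes on $O\cap B$. By unique continuation $a_2=1$, that is, $\gamma_1=\gamma_2$ in $O$.
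\end{proof}

We come to the main result. In its proof the boundary data are converted into interior data by the familiar device of attaching a small ball to the domain.

\begin{theorem}\label{thm:main}
Let $\Omega_1,\Omega_2\subset\R^n$, $n\ge2$, be bounded or unbounded Lipschitz domains. Assume that $\Omega_1\cap B_\Gamma=\Omega_2\cap B_\Gamma$ for a ball $B_\Gamma$ centred at a boundary point, and let $\Gamma=\partial\Omega_1\cap B_\Gamma$. Let $q_j\in L^\infty(\Omega_j)$ be complex valued, and let $A_j$ and $M_{j,\Gamma}(\cdot)$ be the Dirichlet operator and the local Dirichlet-to-Neumann map of $-\Delta+q_j$ on $\Omega_j$. If
\[
 M_{1,\Gamma}(\lambda)=M_{2,\Gamma}(\lambda)\quad\text{for one }\lambda\in\rho(A_1)\cap\rho(A_2),
\]
then $\Omega_1=\Omega_2$ and $q_1=q_2$ almost everywhere.
\end{theorem}

\begin{proof}
Subtracting $\lambda$ from the potentials, we may assume $\lambda=0$. We also assume that $B_\Gamma$ is centred at $0$. Extend $q_j$ by zero, and let $\cL_j=-\Delta+q_j$ and $D_j=\Omega_j\cup B_\eps$. Fix $\chi\in C_c^\infty(B_\Gamma)$ with $\chi=1$ near $0$. We only consider $\eps$ so small that $\chi=1$ near $\overline{B_\eps}$.

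\emph{Step 1.} We show that $\cL_j:H^1_0(D_j)\to H^{-1}(D_j)$ is an isomorphism for all small $\eps$. As this operator equals its transpose, it suffices to show that it is bounded below. Otherwise there are $\eps_k\to0$ and $u_k\in H^1_0(\Omega_j\cup B_{\eps_k})$ with $\|u_k\|_{H^1}=1$ and $\|\cL_ju_k\|_{H^{-1}(\Omega_j\cup B_{\eps_k})}\to0$. Any weak limit point $u$ vanishes outside $\Omega_j$. It belongs to $H^1_0(\Omega_j)$, since the boundary is Lipschitz, and it solves $\cL_ju=0$ in $\Omega_j$. Thus $u=0$, and $u_k\to0$ in $L^2(B_\Gamma)$ by Rellich's theorem. It follows that $\cL_j((1-\chi)u_k)\to0$ in $H^{-1}(\Omega_j)$, so $(1-\chi)u_k\to0$ in $H^1$. Hence $u_k\to0$ in $L^2$. Testing $\cL_ju_k$ with $\overline{u_k}$ gives $\nabla u_k\to0$ in $L^2$, a contradiction.

\emph{Step 2.} Fix such an $\eps$, and let $G_j$ be the Green kernel on $D_j$ from Lemma~\ref{lem:kernel}. Let $U$ be a ball in $B_\eps\setminus\overline{\Omega_1}$. For $F\in C_c^\infty(U)$ let $u_1=\cL_1^{-1}F\in H^1_0(D_1)$. Let $u_2\in\chi u_1+H^1_0(\Omega_2)$ solve $\cL_2u_2=0$ in $\Omega_2$. Then $u_2\in H^1_0(D_2)$ and $u_2=u_1$ in $B_\Gamma\setminus\Omega_1$. Denote by $\fa_j$ the bilinear form of $\cL_j$ on $D_j$. For $v\in H^1_0(D_2)$ we have $(1-\chi)v\in H^1_0(\Omega_2)$, and hence
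\[
 \fa_2(u_2,v)=\fa_2(u_2,\chi v)=\fa_1(u_1,\chi v)=\int Fv .
\]
In the middle equality, the integrals over $\Omega_2$ and $\Omega_1$ agree by the hypothesis, and the remaining integrands are identical. So $u_2=\cL_2^{-1}F$. As $F$ was arbitrary, $G_1=G_2$ on $U^2\setminus\cD$.

\emph{Step 3.} Let $D$ be the component of $D_1\cap D_2$ which contains $B_\eps$. By Theorem~\ref{thm:green}, $q_1=q_2$ in $D$ and $G_1=G_2$ on $D^2\setminus\cD$. Suppose that $D\neq D_1$. Then there is a point $x_0\in\partial D\cap D_1$, and necessarily $x_0\in\partial D_2$. Since $D_1\cap B_\Gamma=D_2\cap B_\Gamma$, we have $x_0\notin B_\Gamma$, so $D_2$ is Lipschitz near $x_0$.

Let $F\in C_c^\infty(D)$. By Kato's inequality, $|\cL_2^{-1}F|$ is a subsolution for $-\Delta-\|q_2\|_\infty$ near $x_0$ with zero boundary values. Hence it tends to zero at $x_0$; see \cite[Section~8.10]{GT}. Since $\cL_1^{-1}F=\cL_2^{-1}F$ in $D$, we get $(\cL_1^{-1}F)(x_0)=0$. Thus $G_1(\cdot,x_0)$ vanishes in $D$ and, by unique continuation, in $D_1\setminus\{x_0\}$. This contradicts \eqref{fund}. Hence $D=D_1$, and likewise $D=D_2$. It follows that $\Omega_1=\Omega_2$ and $q_1=q_2$.
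\end{proof}

The next theorem is the corresponding result for Calder\'on's original equation.

\begin{theorem}\label{thm:cond}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain, let $\Gamma$ be as in Definition~\ref{def:DN}, and let $\gamma_1,\gamma_2$ be positive Lipschitz functions on $\overline\Omega$. If the local Dirichlet-to-Neumann maps of $-\Div\gamma_j\nabla$ satisfy $M_{1,\Gamma}(0)=M_{2,\Gamma}(0)$, then $\gamma_1=\gamma_2$.
\end{theorem}

\begin{proof}
We first recall why $\gamma_1=\gamma_2$ on $\Gamma$, following the idea of \cite{KV84}. Suppose, say, that $\gamma_1(x_0)>\gamma_2(x_0)$ at some $x_0\in\Gamma$. Take real boundary data $g_k$ with $\|g_k\|_{H^{1/2}}=1$ and supports shrinking to $x_0$, and let $u_k$ be the corresponding solutions for $\gamma_1$. Then $u_k\to0$ weakly in $H^1(\Omega)$ and hence strongly in $L^2(\Omega)$, while $\|\nabla u_k\|_{L^2}$ stays bounded away from zero. By Caccioppoli's inequality, $\nabla u_k\to0$ in $L^2$ outside every neighbourhood of $x_0$. For large $k$, Dirichlet's principle gives the contradiction
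\[
 \langle M_{2,\Gamma}(0)g_k,g_k\rangle\le\int_\Omega\gamma_2|\nabla u_k|^2<\int_\Omega\gamma_1|\nabla u_k|^2=\langle M_{1,\Gamma}(0)g_k,g_k\rangle .
\]

Now extend $\gamma_1$ to a positive Lipschitz function on $\R^n$, and put $\gamma_2=\gamma_1$ outside $\overline\Omega$. Let $D$ be the union of $\Omega$ and a small ball concentric with $B_\Gamma$. Both functions are locally Lipschitz in $D$. By the Lax--Milgram lemma, both operators are isomorphisms from $H^1_0(D)$ onto $H^{-1}(D)$. Step~2 of the preceding proof applies without change, and Theorem~\ref{thm:green} gives $\gamma_1=\gamma_2$.
\end{proof}

We record two consequences, one for the operators studied in \cite{BR16} and one for operators on the whole space.

\begin{corollary}
Let $n\ge2$. Then the following assertions hold.
\begin{enumerate}
\item Let $\Omega$ be a connected exterior domain with $C^2$-boundary and let $q\in L^\infty(\Omega)$ be real. For any $\Gamma$ as in Definition~\ref{def:DN} and any $\lambda_0\in\rho(A)$, the operator $M_\Gamma(\lambda_0)$ determines $A$. Hence it determines the whole function $M(\cdot)$, all eigenvalues and eigenspaces, and the absolutely continuous and singular continuous parts of $A$.
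\item Let $H_j=-\Delta+q_j$ in $L^2(\R^n)$ with $q_j\in L^\infty(\R^n)$. If $\mathbf 1_U(H_1-\lambda)^{-1}\mathbf 1_U=\mathbf 1_U(H_2-\lambda)^{-1}\mathbf 1_U$ for one ball $U$ and one $\lambda\in\rho(H_1)\cap\rho(H_2)$, then $q_1=q_2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (i) is a special case of Theorem~\ref{thm:main}. For (ii), let $u\in C_c^\infty(U)$ and $F=(H_1-\lambda)u$. Then $u=(H_2-\lambda)^{-1}F$ in $U$, so that $(H_2-\lambda)u=F$. Hence $q_1=q_2$ in $U$, and Lemma~\ref{lem:kernel} and Theorem~\ref{thm:green} apply with $D=\R^n$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} fails for $n=1$, where $M(\lambda)$ is a single number on the half-line. Connectedness cannot be dropped either, since the data do not depend on components whose closure does not meet $\Gamma$. The proof uses that input and observation take place on the same patch, and it makes no assertion about disjoint sets. Finally, the Dirichlet condition on $\partial\Omega\setminus\Gamma$ serves only to produce the Green kernels and to identify the domain. Theorem~\ref{thm:green} itself involves no boundary condition and allows arbitrary growth of the potential near $\partial D$ and at infinity.
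\end{remark}

\end{document}
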